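# It is NP-hard to beat Marchenko–Pastur: the approximation threshold of maximum-entropy sampling and optimal design

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $\varepsilon>0$, it is NP-hard to approximate the largest $s\times s$ principal minor of a covariance matrix within a factor $(\mathrm e-\varepsilon)^s$. This matches Nikolov's algorithm. Hence, unless P = NP, the factorization bound for maximum-entropy sampling has asymptotically the smallest worst-case gap of any polynomial-time computable bound. The same holds for the generalized factorization bound of Ponte, Fampa and Lee when $s-t=o(t)$. The same reduction gives the exact approximation thresholds of the largest-simplex problem and of D-, A- and E-optimal design at every fixed rational budget ratio. It also shows that improving the Batson–Spielman–Srivastava sparsification bound is NP-hard, even when an exact sparsifier exists.

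## 1. Introduction

### 1.1 The problems and previous results

Let $C$ be an $n\times n$ positive semidefinite matrix and let $t\le s<n$. The *generalized maximum-entropy sampling problem* (GMESP) [LL, PFL] asks for
$$z(C,s,t)=\max_{|S|=s}\ \sum_{\ell=1}^t\log\lambda_\ell(C[S,S]),$$
where $\lambda_\ell$ is the $\ell$-th largest eigenvalue. The case $t=s$ is the *maximum-entropy sampling problem* (MESP), which maximizes $\log\det C[S,S]$.

Much of the work on these problems seeks efficiently computable upper bounds with a small additive gap; see [FL, PFL] and, recently, [R1, R2]. Nikolov [N] introduced the relaxation underlying the *factorization bound* for MESP. He proved that its gap is at most $\log(s^s/s!)<s$, and obtained an $\mathrm e^{s+o(s)}$-approximation of the determinant. Ponte, Fampa and Lee [PFL] extended the bound to GMESP.

The best known hardness was a factor $c^s$ for some constant $c>1$, due to Koutis [K], Çivril and Magdon-Ismail [ÇM2], and Di Summa, Eisenbrand, Faenza and Moldenhauer [DEFM]. The correct base of the exponential has remained open; see the recent accounts in [BX, R3].

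In *optimal design* we are given $h_1,\dots,h_n\in\mathbb Q^d$ and a budget $k=\beta d$ with $\beta\ge1$. We choose a multiset $S$ of size $k$ and form $A=\sum_{j\in S}h_jh_j^\top$. The D-, A- and E-criteria, all to be maximized, are $(\det A)^{1/d}$, $d/\operatorname{tr}A^{-1}$ and $\lambda_{\min}(A)$. Each is $0$ for singular $A$. Put
$$\rho_{\rm D}(\beta)=\frac1{\mathrm e}\Big(\frac{\beta}{\beta-1}\Big)^{\beta-1},\qquad \rho_{\rm A}(\beta)=1-\frac1\beta,\qquad \rho_{\rm E}(\beta)=\big(1-\beta^{-1/2}\big)^2,$$
with $\rho_{\rm D}(1)=1/\mathrm e$. These are the geometric mean, harmonic mean and lower edge of the Marchenko–Pastur law with mean $1$ and ratio $1/\beta$.

These approximation ratios are achieved by Singh and Xie [SX], by Nikolov, Singh and Tantipongpipat [NST], and by Lau, Wang and Zhou [LWZ], respectively. All three algorithms appear in [LWZ, Theorems 1.1–1.3]. On the negative side, APX-hardness [DEFM, NST, ÇM1] and integrality gaps for the standard relaxations [NST] were known, but no matching NP-hardness.

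### 1.2 New results

**Theorem 1.** *Fix a rational $\beta\ge1$ and $\varepsilon\in(0,1)$. There is a rational $\eta_0>0$ for which the following problem is NP-hard. The input is $h_1,\dots,h_n\in\mathbb Q^d$ with $\beta d\in\mathbb Z$ and $\big|\beta\|h_j\|^2-1\big|\le\varepsilon$. The task is to distinguish two cases.*

**YES.** *Some $\beta d$ of the vectors satisfy $\sum h_jh_j^\top=I$.*

**NO.** *Every matrix $A=\sum_jx_jh_jh_j^\top$ with $x\ge0$, $|\operatorname{supp}x|\le\beta d$ and $\operatorname{tr}A=d$ satisfies*

1. $\det(A+\eta_0I)^{1/d}\le\rho_{\rm D}(\beta)+\varepsilon$;
2. $d/\operatorname{tr}A^{-1}\le\rho_{\rm A}(\beta)+\varepsilon$;
3. $\lambda_{\min}(A)\le(1-\beta^{-1/2})^2+\varepsilon$;
4. $\lambda_{\max}(A)\ge(1+\beta^{-1/2})^2-\varepsilon$.

*The reduction is deterministic. The matrix $(h_1\cdots h_n)$ has $O_{\beta,\varepsilon}(1)$ nonzero entries in each row and column. If $\beta=1$, all $h_j$ are unit vectors.*

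**Corollary 2 (MESP).** *For every $\varepsilon>0$ it is NP-hard to distinguish, for a correlation matrix $C$ and an integer $s$, between:*

- *$C[S,S]=I$ for some $S$ of size $s$;*
- *$\det C[S,S]\le(1/\mathrm e+\varepsilon)^s$ for every $S$ of size $s$.*

*This holds even if $C$ is positive definite, has condition number $O_\varepsilon(1)$, and has $O_\varepsilon(1)$ nonzero entries per row.*

*Thus, unless P = NP, no polynomial-time upper bound for MESP always has gap at most $(1-\varepsilon)s$. The bases of the exponentials are also optimal in the $\mathrm e^{d/2+o(d)}$-approximation of the largest $d$-simplex [N], and in the $\mathrm e^d$-estimate of the largest determinant under partition constraints [NS].*

**Corollary 3 (GMESP).** *The generalized factorization bound exceeds $z(C,s,t)$ by at most $t+t\log(s/t)$. Unless P = NP, no polynomial-time upper bound always has gap at most*

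- *$(1-\varepsilon)t$, when $s=t+o(t)$ is a prescribed polynomial-time computable function of $t$;*
- *$\big(\log(1/\rho_{\rm D}(\beta))-\varepsilon\big)t$, when $s=\beta t$ for a fixed rational $\beta\ge1$.*

**Corollary 4 (optimal design).** *For every rational $\beta\ge1$ and $\varepsilon>0$, it is NP-hard to approximate D-, A- or E-optimal design with budget $\beta d$ within $\rho_{\rm D}(\beta)+\varepsilon$, $\rho_{\rm A}(\beta)+\varepsilon$ or $\rho_{\rm E}(\beta)+\varepsilon$, respectively. The hardness holds with or without repetitions. In particular, unless P = NP, A- and E-design have no constant-factor approximation when $k=d$.*

Given $\sum_j c_jh_jh_j^\top=I$ with $c>0$, and given $\beta>1$, Batson, Spielman and Srivastava [BSS] find in polynomial time a reweighting with at most $\beta d$ terms and condition number at most
$$\kappa(\beta)=\Big(\frac{\sqrt\beta+1}{\sqrt\beta-1}\Big)^2.$$

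**Corollary 5 (sparsification).** *For every rational $\beta>1$ and $\varepsilon>0$, it is NP-hard to achieve condition number $\kappa(\beta)-\varepsilon$ with $\beta d$ terms, even when condition number $1$ is achievable.*

Previously, $\kappa(\beta)$ was shown to be optimal for an online game [ST], and hardness up to constant factors was known for the related Weaver problem [SZ].

The results are asymptotic, and the constants in the reduction are very large. The threshold for GMESP with $s/t$ bounded away from $1$ remains open.

### 1.3 Method

We start from Feige's set system for maximum coverage [F]. We replace each point by $M$ coordinates and place a generic tight frame on the coordinates of each set. An exact cover gives the YES case.

The difficulty is that a solution need not choose whole sets. It may take a few vectors from each frame, with arbitrary weights. A frame, however, has order $M^2$ random parameters, while a weighting has only order $M$. We use this to find one finite list of frames for which *every* weighting approximately obeys the scalar equations of free addition (Section 3).

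Label Cover soundness turns those equations into a single inequality (Section 4). Informally, it says that a chosen vector is on average no better placed, relative to the other chosen vectors, than a random direction. Three choices of test function in this inequality give the four conclusions (Section 5).

## 2. The reduction

A *Label Cover* instance consists of a simple biregular bipartite graph $(U,V,E)$, label sets $\Sigma_U,\Sigma_V$, and maps $\pi_e:\Sigma_U\to\Sigma_V$ for $e\in E$. A labeling $(a_u),(b_v)$ satisfies $e=(u,v)$ if $\pi_e(a_u)=b_v$. The *value* is the largest fraction of edges satisfied by a labeling. We call the two degrees and the two label-set sizes the *parameters*.

We use the following standard consequence of the PCP theorem [ALMSS] and parallel repetition [Raz], applied to Feige's 3SAT-5 [F].

> For every $\delta>0$ there are fixed parameters for which it is NP-hard to distinguish instances of value $1$ from instances of value at most $\delta$.

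**The set system.** Let $E(u)$ and $E(v)$ denote the edges at a vertex. Define
$$\Omega_v=\{(v,f): f:\Sigma_V\to E(v)\},\qquad \Omega=\bigcup_v\Omega_v .$$
For $\alpha=(u,a)\in U\times\Sigma_U$, put
$$S_\alpha=\bigcup_{e=(u,v)\in E(u)}\{(v,f):f(\pi_e(a))=e\}.$$
The pieces of this union are disjoint, and each has size $|\Omega|/|E|$. So every $S_\alpha$ has size $N=|\Omega|/|U|$. Every point lies in at most $D$ of the sets, where $N$ and $D$ depend only on the parameters. We write $\alpha\ni i$ for $i\in S_\alpha$.

**The vectors.** Let $M$ be an integer such that $q=\beta NM$ is an integer, and put $d=M|\Omega|$. Each point of $\Omega$ owns $M$ coordinates of $\mathbb R^d$.

Order each $S_\alpha$. Let $J_\alpha:\mathbb R^q\to\mathbb R^d$ send the first $NM$ basis vectors, in order, to the coordinates owned by $S_\alpha$, and send the others to zero. Given $O_\alpha\in SO(q)$, our vectors are the columns of the matrices $J_\alpha O_\alpha$. We write $j\in\alpha$ if $h_j$ is a column of $J_\alpha O_\alpha$. Then
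$$\sum_{j\in\alpha}h_jh_j^\top=\Pi_\alpha,$$
the projection onto the coordinates owned by $S_\alpha$. In particular,
$$\|h_j\|\le1,\qquad \sum_jh_jh_j^\top\preceq DI,\qquad n=\beta d\,|\Sigma_U|\le\beta Dd .$$
If $\beta=1$, the $h_j$ are unit vectors.

**Completeness.** Suppose a labeling satisfies every edge. Then $(v,f)\in S_{(u,a_u)}$ exactly when $f(b_v)=(u,v)$. So the sets $S_{(u,a_u)}$ partition $\Omega$. Their $q|U|=\beta d$ vectors satisfy $\sum h_jh_j^\top=I$, for any choice of the $O_\alpha$.

**Notation.** For $x\ge0$ and a scalar $\eta$, put
$$A_\alpha=\sum_{j\in\alpha}x_jh_jh_j^\top,\qquad A=\sum_\alpha A_\alpha,\qquad R=(A+\eta I)^{-1}.$$
Let $\tau_i(B)$ be the average diagonal entry of $B$ over the coordinates owned by $i$. Define
$$g_i=\tau_i(R),\qquad r_j=h_j^\top Rh_j,\qquad\theta_j=x_jr_j .$$
Let $g_\alpha$ be the average of $g_i$ over $i\in S_\alpha$. Let $r_\alpha$ and $\theta_\alpha$ be the averages of $r_j$ and $\theta_j$ over $j\in\alpha$. Then $r_\alpha=g_\alpha/\beta$.

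For $K\ge1$, call $(x,\eta)$ **$K$-admissible** if $\operatorname{tr}A\le d$, $\eta\in[-K,K]$, the matrix $A+\eta I$ is positive or negative definite, and $\|R\|\le K$. For such a pair, all $g_i$ and $r_j$ have the same sign. Define
$$y_\alpha=\frac{\theta_\alpha}{r_\alpha}\ge0,\qquad w_j=x_j\|h_j\|^2,\qquad\omega_j=\frac{\|h_j\|^2}{r_j}-w_j .$$
Then
$$\theta_j=\frac{w_j}{\omega_j+w_j},\qquad\sum_{j\in\alpha}|\theta_j|=NM\,y_\alpha|g_\alpha|. \tag{1}$$

Let $X$ have columns $\sqrt{x_j}\,h_j$. The $\theta_j$ are the diagonal entries of $\Theta=X^\top RX$. The nonzero eigenvalues of $\Theta$ have the form $\lambda/(\lambda+\eta)$, where $\lambda$ is an eigenvalue of $A$. Hence
$$|g_i|,|r_j|\le K,\qquad|\theta_j|\le\|\Theta\|\le1+K^2,\qquad 1/|g_i|\le K+\tau_i(A). \tag{2}$$
The last bound is Jensen's inequality for the function $1/t$.

## 3. Choosing the frames

**Lemma 6.** *Fix $\beta,N,D,K$ and $\xi\in(0,\frac12)$. There are an integer $M$ and a deterministic polynomial-time algorithm with the following property. Given any system of sets of size $N$, with each point in at most $D$ sets, the algorithm chooses rational $O_\alpha\in SO(q)$ such that $\big|\beta\|h_j\|^2-1\big|\le\xi$ for all $j$. Moreover, for every $K$-admissible pair:*

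**(i)** *$\big|1/g_i-\eta-\sum_{\alpha\ni i}y_\alpha\big|\le\xi$ for all but $\xi|\Omega|$ points $i$;*

**(ii)** *$\omega_j\ge1/g_\alpha-y_\alpha-\xi$ for all but $\xi d$ indices $j$, where $j\in\alpha$.*

**Proof.** Fix constants $\kappa,\xi_1\in(0,\frac12)$ and $T\ge1$, to be chosen in Step 3. We first take $x\in[0,T]^n$ and replace $\eta$ by a complex number $\zeta$ in the segment
$$\Gamma=\{\zeta:|\operatorname{Re}\zeta|\le K,\ \operatorname{Im}\zeta=\kappa\}.$$
Then $\|A\|\le TD$ and $\|R\|\le1/\kappa$. Implicit constants in Steps 1 and 2 are independent of $M$ and of the set system. For $i\in S_\alpha$ and $j\in\alpha$, define
$$Z_{i\alpha}=r_\alpha\,\tau_i(A_\alpha R)-\theta_\alpha g_i,\qquad Z_j=r_\alpha(1-\theta_j)-(1-\theta_\alpha)r_j .$$
For $c\in\mathbb C^q$ with $\|c\|_\infty\le1$, put $Z_{\alpha,c}=\frac1q\sum_{j\in\alpha}c_jZ_j$.

**Step 1: identities in expectation.** We claim that, if the $O_\alpha$ are independent and Haar distributed, then
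$$\mathbb E Z_{i\alpha}=O(1/M),\qquad\mathbb EZ_{\alpha,c}=O(1/M). \tag{3}$$
We use the invariance argument that Pastur and Vasilchuk [PV] gave for free addition.

Fix $\alpha$. Put $\tilde R=J_\alpha^\top RJ_\alpha$ and $W=O_\alpha\operatorname{diag}(x_j)_{j\in\alpha}O_\alpha^\top$, so that $A_\alpha=J_\alpha WJ_\alpha^\top$. Let $\Xi_{\mu\nu}=\mathbf e_\mu\mathbf e_\nu^\top-\mathbf e_\nu\mathbf e_\mu^\top$.

The substitution $O_\alpha\mapsto\exp(t\Xi_{\mu\nu})O_\alpha$ preserves Haar measure. So the derivative at $t=0$ of any smooth function has mean zero. The derivative of $\tilde R$ is $-\tilde R[\Xi_{\mu\nu},W]\tilde R$. For $q\times q$ matrices $P,Q$ of bounded norm,
$$\sum_{\mu,\nu}(P\,\Xi_{\mu\nu}Q)_{\mu\nu}=\operatorname{tr}P\operatorname{tr}Q-\operatorname{tr}(PQ^\top)=\operatorname{tr}P\operatorname{tr}Q+O(q).$$
Let $B$ be a fixed matrix of bounded norm. Differentiating $(\tilde RB)_{\mu\nu}$ along $\Xi_{\mu\nu}$ and summing gives
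$$\mathbb E\big[-\operatorname{tr}\tilde R\,\operatorname{tr}(W\tilde RB)+\operatorname{tr}(\tilde RW)\operatorname{tr}(\tilde RB)\big]=O(q).$$
Take $B$ to be the projection onto the $M$ coordinates that $J_\alpha$ maps to those owned by $i$. The bracket equals $-qMZ_{i\alpha}$, which proves the first claim.

Next take $B=O_\alpha\operatorname{diag}(c)O_\alpha^\top$. This matrix has derivative $[\Xi_{\mu\nu},B]$, which adds $\operatorname{tr}\tilde R\operatorname{tr}B-q\operatorname{tr}(\tilde RB)$ to the bracket. The bracket becomes
$$q\sum_{j\in\alpha}c_j(-r_\alpha\theta_j+\theta_\alpha r_j+r_\alpha-r_j)=q^2Z_{\alpha,c}.$$
This proves (3).

**Step 2: one finite list of frames works for all bounded weights.** We show that, for suitable $M$, we can choose the $O_\alpha$ so that $\big|\beta\|h_j\|^2-1\big|\le\xi_1$ and
$$|Z_{i\alpha}|\le\xi_1,\qquad\frac1q\sum_{j\in\alpha}|Z_j|\le\xi_1 \tag{4}$$
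for all $\alpha$, $i\in S_\alpha$, $x\in[0,T]^n$ and $\zeta\in\Gamma$.

Call two sets adjacent if they intersect. This graph has degree at most $ND$. Let $Z$ be $Z_{i\alpha}$ or $Z_{\alpha,c}$. Let $Z^{\rm loc}$ be the same quantity after deleting all sets at distance greater than $\ell$ from $\alpha$.

For a polynomial $p$ of degree at most $\ell$, this deletion does not change $\Pi_\alpha p(A)\Pi_\alpha$. Such polynomials approximate $1/(t+\zeta)$ on $[0,TD]$ as $\ell\to\infty$, uniformly in $\zeta\in\Gamma$. Moreover, $Z$ depends on the other sets only through $\tilde R$, and is $O(1)$-Lipschitz in $\tilde R$ for the operator norm. We can therefore fix $\ell$, independently of $M$, so that always $|Z-Z^{\rm loc}|\le\xi_1/2$.

Greedily color the sets so that distinct sets within distance $2\ell$ get different colors. This uses $O(1)$ colors. We will use one orthogonal matrix per color. The ball of radius $\ell$ around $\alpha$, with its colors, orderings and intersections, has one of $O(1)$ isomorphism types. Its sets have distinct colors.

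Choose the matrices of the colors independently from Haar measure. Fix a type, a point $i$, and $(x,c,\zeta)$. Step 1, applied to the ball, gives $\mathbb EZ^{\rm loc}=O(1/M)$.

The quantity $Z^{\rm loc}$ is a polynomial of degree two in normalized traces of products of $O(1)$ matrices. These matrices have size $O(M)$ and bounded norm, and are $O(1)$-Lipschitz functions of the Haar matrices in Frobenius norm. By Cauchy–Schwarz, $Z^{\rm loc}$ is $O(M^{-1/2})$-Lipschitz.

We use Gromov–Milman concentration in the form of [Me, Theorem 5.17]. A real $L$-Lipschitz function on a product of copies of $SO(q)$, with the Frobenius metric, deviates from its mean by more than $t$ with probability at most $2\exp(-c_0qt^2/L^2)$. Here $c_0>0$ is absolute and $q\ge3$. Applying this to real and imaginary parts gives, for large $M$,
$$\Pr\big[|Z^{\rm loc}|>\xi_1/8\big]\le\exp(-\Omega(M^2)).$$

The parameters $(x,c,\zeta)$ on the ball have $O(M)$ bounded coordinates, and $Z^{\rm loc}$ is $O(1)$-Lipschitz in them for the sup norm. Take a union bound over a net of size $\exp(O(M))$ and over the types and points. With probability tending to $1$, we get $|Z^{\rm loc}|\le\xi_1/4$ in all cases simultaneously.

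Each column of a Haar matrix is uniform on the sphere. The squared norm of its first $q/\beta$ coordinates is within $\xi_1/(2\beta)$ of $1/\beta$, except with probability $\exp(-\Omega(M))$. There are only $O(M)$ columns in the list.

So a suitable list exists for some $M$. Rational matrices are dense in $SO(q)$, by the Cayley transform. A small perturbation therefore makes the list rational, while keeping $|Z^{\rm loc}|\le\xi_1/2$ and the required norm bound. This finite list is independent of the input and is built into the algorithm. Maximizing over $c$ gives (4).

**Step 3: arbitrary weights and real $\eta$.** For a point $i$, define
$$Z_i^*=(1-\zeta g_i)\prod_{\alpha\ni i}r_\alpha-g_i\sum_{\alpha\ni i}\theta_\alpha\prod_{\alpha'\ni i,\ \alpha'\ne\alpha}r_{\alpha'} .$$
Since $\sum_{\alpha\ni i}\tau_i(A_\alpha R)=\tau_i(AR)=1-\zeta g_i$, we have
$$Z_i^*=\sum_{\alpha\ni i}Z_{i\alpha}\prod_{\alpha'\ni i,\ \alpha'\neq\alpha}r_{\alpha'}. \tag{5}$$
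Put
$$\mathcal E(x,\zeta)=\frac1{|\Omega|}\sum_i|Z_i^*|+\frac1d\sum_j|Z_j| .$$

Consider two pairs $(x,\zeta)$ and $(x',\zeta')$, for both of which $|\zeta|,\|R\|,\|\Theta\|\le L$. With $\|\cdot\|_1$ the trace norm,
$$M\sum_i|g_i-g_i'|\le\|R-R'\|_1,\quad\sum_j|r_j-r_j'|\le D\|R-R'\|_1,\quad\sum_j|\theta_j-\theta_j'|\le\|\Theta-\Theta'\|_1 .$$
The terms $Z_i^*$ and $Z_j$ are polynomials of bounded degree in $\zeta$, these quantities and their averages. Hence
$$|\mathcal E(x,\zeta)-\mathcal E(x',\zeta')|\le C_L\Big(|\zeta-\zeta'|+\frac{\|R-R'\|_1+\|\Theta-\Theta'\|_1}{d}\Big), \tag{6}$$
where $C_L$ depends only on $L,\beta,N,D$.

Let $(x,\eta)$ be $K$-admissible. We make two changes.

First replace $\eta$ by $\zeta=\eta+\mathrm i\kappa$. The eigenvalues $1/(\lambda+\eta)$ of $R$ and $\lambda/(\lambda+\eta)$ of $\Theta$ do not grow in modulus, and move by $O_K(\kappa)$. There are at most $d$ of each, and the eigenvectors do not change. By (6), $\mathcal E$ changes by at most $C\kappa$, with $C$ independent of $\kappa,T,M$.

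Next obtain $x'$ by setting all entries of $x$ larger than $T$ to zero. Since $\|h_j\|^2\ge1/(2\beta)$, there are at most $2\beta d/T$ such entries. We have $R=(XX^\top+\zeta I)^{-1}$ and $\Theta=I-\zeta(X^\top X+\zeta I)^{-1}$. So both matrices change by rank at most $4\beta d/T$, and both have norm $O_K(1/\kappa)$. By (6), $\mathcal E$ changes by at most $C'_\kappa/T$.

Finally, (4) and (5) give $\mathcal E(x',\zeta)\le C''_\kappa\xi_1$. The constants $C'_\kappa,C''_\kappa$ are independent of $T$ and $M$. Given $\xi_0>0$, choose $\kappa$, then $T$, then $\xi_1\le\xi_0$. We obtain
$$\mathcal E(x,\eta)\le\xi_0\quad\text{for every $K$-admissible pair.} \tag{7}$$

**Step 4: division.** As in (2), Jensen's inequality gives
$$\frac1{|g_\alpha|}\le K+\frac1N\sum_{i\in S_\alpha}\tau_i(A),\qquad\frac{\|h_j\|^2}{|r_j|}\le K+\frac{h_j^\top Ah_j}{\|h_j\|^2}.$$
Also $\sum_i\tau_i(A)\le|\Omega|$ and $\sum_jh_j^\top Ah_j\le Dd$. By Markov's inequality there is $c_1>0$, depending only on $\beta,N,D,K,\xi$, such that:

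- for all but $\xi|\Omega|/2$ points $i$, we have $|g_i|\ge c_1$, and $|r_\alpha|\ge c_1$ for every $\alpha\ni i$;
- for all but $\xi d/2$ indices $j$, we have $|r_j|,|r_\alpha|\ge c_1$, where $j\in\alpha$.

Now use the identities
$$\frac1{g_i}-\eta-\sum_{\alpha\ni i}y_\alpha=\frac{Z_i^*}{g_i\prod_{\alpha\ni i}r_\alpha},\qquad\omega_j=\|h_j\|^2\Big(\frac1{r_\alpha}-y_\alpha+\frac{Z_j}{r_\alpha r_j}\Big).$$
For small enough $\xi_0$, (7) and Markov's inequality give (i).

For the retained indices $j$, we have $|1/r_\alpha-y_\alpha|\le(2+K^2)/c_1$, and $\|h_j\|^2$ is within $\xi_0$ of $1/\beta$. So for small enough $\xi_0$, and all but $\xi d$ indices, $\omega_j$ is within $\xi$ of
$$\frac1\beta\Big(\frac1{r_\alpha}-y_\alpha\Big)=\frac1{g_\alpha}-\frac{y_\alpha}\beta\ge\frac1{g_\alpha}-y_\alpha .$$
This proves (ii). ∎

## 4. The soundness inequality

Given nonnegative numbers $y_{(u,a)}$ and an edge $e=(u,v)$, write
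$$Y_{e,b}=\sum_{a:\pi_e(a)=b}y_{(u,a)},\qquad Y_u=\sum_ay_{(u,a)},\qquad L_v=\operatorname*{avg}_{(u,v)\in E(v)}Y_u .$$
Fix $\gamma\in(0,1)$. Call a label $b$ **popular** at $v$ if $Y_{e,b}>\gamma$ for more than a $\gamma$ fraction of the edges $e\in E(v)$. Let $\mathcal P_v$ be the set of popular labels.

**Lemma 7.** *Let $V'\subseteq V$ satisfy $\sum_{v\in V'}L_v\le B|V|$. If the instance has value at most $\gamma^8/B^3$, then*
$$\frac1{|V|}\sum_{v\in V'}\min\Big\{1,\ \sum_{b\in\mathcal P_v}\operatorname*{avg}_{e\in E(v)}\min(1,Y_{e,b})\Big\}\le3\gamma .$$

**Proof.** Vertices with $L_v>B/\gamma$ contribute at most $\gamma$. Since $L_v\ge\gamma^2|\mathcal P_v|$, every other vertex of $V'$ has $|\mathcal P_v|\le B/\gamma^3$. For these vertices we drop the outer minimum and sum over edges.

At most $\gamma^4|E|/B$ of their edges have $Y_u>B^2/\gamma^4$. Each contributes at most $|\mathcal P_v|/|E|$, so together they contribute at most $\gamma$.

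Label each $u$ by $a$ with probability $y_{(u,a)}/Y_u$, and each $v$ uniformly from $\mathcal P_v$. Use arbitrary labels where this is undefined. Each remaining edge is satisfied with probability at least $(\gamma^7/B^3)\sum_{b\in\mathcal P_v}Y_{e,b}$. The bound on the value shows that these edges contribute at most $\gamma$. ∎

Call a Lipschitz function $\Phi:\mathbb R\to[-K,K]$ a **$(K,\eta)$-test function** if it is concave on $[\eta,\infty)$ and
$$0\le\Phi'(t)\le\frac K{1+t^2}\quad\text{almost everywhere.}$$
Then $\Phi$ is $K$-Lipschitz, and $t\mapsto\Phi(1/t)$ is $K$-Lipschitz on each of $(-\infty,0)$ and $(0,\infty)$. Let $m_v$ be the average of $g_i$ over $i\in\Omega_v$.

**Proposition 8.** *For all $K\ge1$ and $\varepsilon_1\in(0,1)$ there is $\delta>0$ with the following property. Fix $\beta$ and any Label Cover parameters, and construct the vectors by Lemma 6 with $\xi$ sufficiently small. If the instance has value at most $\delta$, then every $K$-admissible $(x,\eta)$ and every $(K,\eta)$-test function satisfy*
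$$\frac1d\sum_j|\theta_j|\,\Phi(\omega_j)\ \ge\ \operatorname*{avg}_{v\in V}\,|1-\eta m_v|\,\Phi(1/m_v)-\varepsilon_1. \tag{8}$$

**Proof.** Put $\gamma=\varepsilon_1/(80K^5)$, $B=2K+2$ and $\delta=\gamma^8/B^3$. Below, $o(1)$ tends to zero as $\xi\to0$, with $\beta$, $K$ and the Label Cover parameters fixed. It is uniform in $M$, the instance, $x$, $\eta$ and $\Phi$.

Call $v\in V$ *good* if Lemma 6(i) holds at every point of $\Omega_v$. Call $u\in U$ good if all its neighbors are good. Block sizes and degrees are fixed, so all but an $o(1)$ fraction of each side is good.

For $i=(v,f)$, put
$$\sigma_i=\eta+\sum_{\alpha\ni i}y_\alpha=\eta+\sum_{b\in\Sigma_V}Y_{f(b),b}.$$
For uniformly random $f$, the summands on the right are independent.

Assume $\xi\le1/(2K)$, and let $v$ be good. For $i\in\Omega_v$, Lemma 6(i) and (2) show that $\sigma_i$ has the sign of $R$ and that
$$|\sigma_i|\ge\frac1{2K},\qquad\Big|g_i-\frac1{\sigma_i}\Big|\le\xi\,\frac{|g_i|}{|\sigma_i|},\qquad0\le\sigma_i-\eta\le\tau_i(A)+2K+1. \tag{9}$$
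The average of $\sigma_i-\eta$ over $\Omega_v$ is $L_v$. Since $\operatorname{tr}A\le d$, Lemma 7 applies to the set $V'$ of good vertices.

For good $v$ and $e\in E(v)$, with expectations over $f$, define
$$\hat m_v=\mathbb E\frac1\sigma,\qquad\hat g_{e,b}=\mathbb E\Big[\frac1\sigma\ \Big|\ f(b)=e\Big],\qquad p_{e,b}=Y_{e,b}|\hat g_{e,b}|,\qquad\omega_{e,b}=\frac1{\hat g_{e,b}}-Y_{e,b}.$$
Given $f(b)=e$, we have $\sigma\ge\eta+Y_{e,b}$. The harmonic mean of numbers of one sign is at least their minimum, so $\omega_{e,b}\ge\eta$. Since $(\sigma-\eta)/|\sigma|\le3K^2$, we also have
$$\sum_b\operatorname*{avg}_{e\in E(v)}p_{e,b}=\mathbb E\frac{\sigma-\eta}{|\sigma|}=|1-\eta\hat m_v|\le3K^2,\qquad p_{e,b}\le3K^2\min(1,Y_{e,b}). \tag{10}$$

**From vectors to edges.** Let $\alpha=(u,a)$ with $u$ good. Let $\hat g_\alpha$ be the average of $1/\sigma_i$ over $S_\alpha$. Equivalently, it is the average of $\hat g_{e,\pi_e(a)}$ over $e\in E(u)$.

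By (9), $|g_\alpha-\hat g_\alpha|\le N\xi|g_\alpha||\hat g_\alpha|$. Hence $1/g_\alpha=1/\hat g_\alpha+o(1)$. Since $y_\alpha|g_\alpha|=\beta|\theta_\alpha|$ is bounded, also $y_\alpha|g_\alpha|=y_\alpha|\hat g_\alpha|+o(1)$.

Each $|\theta_j|$ is at most $1+K^2$ and $|\Phi|\le K$, so $o(d)$ exceptional indices contribute $o(d)$. Lemma 6(ii), identity (1) and $NM/d=1/|U|$ now give
$$\frac1d\sum_j|\theta_j|\Phi(\omega_j)\ge\frac1{|U|}\sum_{\alpha=(u,a),\ u\text{ good}}y_\alpha|\hat g_\alpha|\,\Phi\Big(\frac1{\hat g_\alpha}-y_\alpha\Big)-o(1).$$

The number $1/\hat g_\alpha-y_\alpha$ is the weighted mean of the numbers $1/\hat g_{e,\pi_e(a)}-y_\alpha$, with weights proportional to $|\hat g_{e,\pi_e(a)}|$. Each of these numbers is at least $\omega_{e,\pi_e(a)}\ge\eta$. By concavity and monotonicity,
$$|\hat g_\alpha|\,\Phi\Big(\frac1{\hat g_\alpha}-y_\alpha\Big)\ge\operatorname*{avg}_{e\in E(u)}|\hat g_{e,\pi_e(a)}|\,\Phi(\omega_{e,\pi_e(a)}).$$
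Multiply by $y_\alpha$ and sum. Edges with good $v$ and bad $u$ form an $o(1)$ fraction of $E$, and their terms are bounded by (10). Therefore
$$\frac1d\sum_j|\theta_j|\Phi(\omega_j)\ge\frac1{|V|}\sum_{v\text{ good}}\ \sum_b\operatorname*{avg}_{e\in E(v)}p_{e,b}\,\Phi(\omega_{e,b})-o(1). \tag{11}$$

**Unpopular labels.** Fix a good $v$ and $b\notin\mathcal P_v$. The variable $\sigma'=\sigma-Y_{f(b),b}$ is independent of $f(b)$. Let $Y_0$ and $Y_1$ be the minimum and maximum of $Y_{e,b}$ over $e\in E(v)$. Since $b$ is unpopular, $Y_0\le\gamma$.

For $Y\in[Y_0,Y_1]$, the number $\sigma'+Y$ lies between two values of $\sigma$ on $\Omega_v$. So it has the sign of $R$ and modulus at least $1/(2K)$. Put
$$G(Y)=\mathbb E\frac1{\sigma'+Y}.$$
Then $\hat g_{e,b}=G(Y_{e,b})$, $|G|\le2K$ and $|G'|\le4K^2$. By Cauchy–Schwarz,
$$\frac{d}{dY}\Big(\frac1{G(Y)}-Y\Big)=\frac{\mathbb E(\sigma'+Y)^{-2}}{G(Y)^2}-1\ge0 .$$
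Hence $\omega_{e,b}\ge1/G(Y_0)-\gamma$ for *every* $e\in E(v)$, including the edges where $Y_{e,b}$ is large.

Also $\hat m_v=\operatorname{avg}_eG(Y_{e,b})$, and $Y_{e,b}\le\gamma$ for at least a $1-\gamma$ fraction of these edges. Thus
$$|\hat m_v-G(Y_0)|\le4K^2\gamma+2K\gamma\le6K^2\gamma .$$
The two Lipschitz properties of $\Phi$ give
$$\Phi(\omega_{e,b})\ge\Phi(1/\hat m_v)-7K^3\gamma. \tag{12}$$

**Conclusion.** For popular $b$, use the trivial bound $\Phi(\omega_{e,b})\ge\Phi(1/\hat m_v)-2K$. By (10) and Lemma 7,
$$\frac1{|V|}\sum_{v\text{ good}}\ \sum_{b\in\mathcal P_v}\operatorname*{avg}_{e\in E(v)}p_{e,b}\le9K^2\gamma .$$
With (10) and (12), this shows that the right side of (11) is at least
$$\frac1{|V|}\sum_{v\text{ good}}|1-\eta\hat m_v|\,\Phi(1/\hat m_v)-21K^5\gamma-18K^3\gamma-o(1).$$
By (9), replacing $\hat m_v$ with $m_v$ costs $o(1)$. So does restoring the bad vertices. Since $39K^5\gamma<\varepsilon_1/2$, inequality (8) holds for small $\xi$. ∎

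## 5. Proof of Theorem 1

The shifts and test functions used below depend only on $\beta$ and $\varepsilon$. We choose the constants in this order:

1. $K$ large and $\varepsilon_1$ small, as required below;
2. $\delta$ from Proposition 8, which fixes the Label Cover parameters and hence $N,D$;
3. $\xi\le\varepsilon$ from Proposition 8;
4. $M$ and the frames from Lemma 6.

All are constants, so the reduction takes polynomial time and has the stated sparsity. Completeness was proved in Section 2.

Suppose the instance has value at most $\delta$, and let $A$ be as in the NO case. Sums over $j$ now run over a set of exactly $\beta d$ indices containing $\operatorname{supp}x$. Thus $\sum_jw_j=d$.

### 5.1 The resolvent: conclusions 1 and 2

Let $\eta$ range over a fixed compact interval in $(0,\infty)$, and take $\Phi(t)=-1/\max(t,\eta)$. For large $K$, the pair $(x,\eta)$ is admissible and $\Phi$ is a test function throughout the interval. Put
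$$P=P(\eta)=\frac1d\operatorname{tr}(AR)=\frac1d\sum_j\theta_j=1-\eta\operatorname*{avg}_vm_v\in(0,1).$$
Since $A\succeq x_jh_jh_j^\top$, we have $r_j\le\|h_j\|^2/(\eta+w_j)$, that is, $\omega_j\ge\eta$. Also $1/m_v\ge\eta$. So (8) and the concavity of $m(1-\eta m)$ give
$$\frac1d\sum_j\frac{\theta_j}{\omega_j}\le\operatorname*{avg}_vm_v(1-\eta m_v)+\varepsilon_1\le\frac{P(1-P)}\eta+\varepsilon_1 .$$
By (1), $\theta_j/\omega_j=\theta_j^2/(w_j(1-\theta_j))$ when $w_j>0$. Cauchy–Schwarz and the convexity of $\theta/\sqrt{1-\theta}$ on $[0,1)$ give
$$\frac1d\sum_j\frac{\theta_j}{\omega_j}\ge\Big(\frac1d\sum_j\frac{\theta_j}{\sqrt{1-\theta_j}}\Big)^2\ge\frac{P^2}{1-P/\beta}.$$
Combining the two displays,
$$P\big(\eta P-(1-P)(1-P/\beta)\big)\le\eta\varepsilon_1. \tag{13}$$

The function $Q(p)=(1-p)(1-p/\beta)/p$ is a decreasing bijection from $(0,1)$ to $(0,\infty)$. Let $P_*(\eta)$ be its inverse. If $P>P_*$, the left side of (13) is at least $\eta P(P-P_*)\ge\eta(P-P_*)^2$. Therefore
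$$P(\eta)\le P_*(\eta)+\sqrt{\varepsilon_1}. \tag{14}$$

*Conclusion 1.* We have
$$\frac1d\log\det(A+\eta_0I)=\log\eta_0+\int_{\eta_0}^\infty P(\eta)\frac{d\eta}\eta .$$
Use (14) on $[\eta_0,\eta_1]$, and use $P(\eta)\le1/\eta$ beyond $\eta_1$. With $p_0=P_*(\eta_0)$, integration by parts gives
$$\int_{\eta_0}^\infty P_*(\eta)\frac{d\eta}\eta=-p_0\log\eta_0+\int_0^{p_0}\log Q(p)\,dp .$$
For $\eta_0\le1$ we have $(1-p_0)\log\eta_0\le0$, so
$$\frac1d\log\det(A+\eta_0I)\le\int_0^{p_0}\log Q(p)\,dp+\frac1{\eta_1}+\sqrt{\varepsilon_1}\,\log\frac{\eta_1}{\eta_0}.$$
As $\eta_0\to0$, the integral tends to
$$\int_0^1\log Q(p)\,dp=\int_0^1\log(1-p/\beta)\,dp=\log\rho_{\rm D}(\beta).$$
Choose a small rational $\eta_0$, then $\eta_1$ large, then $\varepsilon_1$ small.

*Conclusion 2.* For nonsingular $A$, (14) gives
$$\frac1d\operatorname{tr}A^{-1}\ge\frac{1-P(\eta)}\eta\ge\frac{P_*(\eta)}{1-P_*(\eta)/\beta}-\frac{\sqrt{\varepsilon_1}}\eta .$$
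As $\eta\to0$, the first term on the right tends to $1/\rho_{\rm A}(\beta)$, which is $+\infty$ if $\beta=1$. Choose $\eta$ small and then $\varepsilon_1$ small.

### 5.2 The lower edge: conclusion 3

Suppose conclusion 3 fails. Put $z=(1-\beta^{-1/2})^2+\varepsilon/2$ and $\eta=-z$. Then $R\succ0$ and $\|R\|\le2/\varepsilon$. Use the test function
$$\Phi(t)=\frac t{t+z}\quad(t\ge0),\qquad\Phi(t)=\max(t/z,-1)\quad(t\le0).$$
Since $(1+zm_v)\Phi(1/m_v)=1$, inequality (8) gives $\sum_j\theta_j\Phi(\omega_j)\ge(1-\varepsilon_1)d$.

Let $\varphi(w)=w/(\sqrt w+\sqrt z)^2$. For $\omega>0$, the AM–GM inequality gives $(\omega+w)(\omega+z)\ge\omega(\sqrt w+\sqrt z)^2$. By (1), $\theta_j\Phi(\omega_j)\le\varphi(w_j)$ when $\omega_j>0$. The same bound is trivial when $\omega_j\le0$.

The derivative $\varphi'(w)=\sqrt z/(\sqrt w+\sqrt z)^3$ is decreasing, so $\varphi$ is concave. Therefore
$$1-\varepsilon_1\le\beta\,\varphi(1/\beta)=\big(\beta^{-1/2}+\sqrt z\big)^{-2}.$$
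The right side is a constant less than $1$. This is a contradiction for small $\varepsilon_1$.

### 5.3 The upper edge: conclusion 4

Suppose conclusion 4 fails. Put $z=(1+\beta^{-1/2})^2-\varepsilon/2$ and $\eta=-z$. Then $R\prec0$, $\|R\|\le2/\varepsilon$ and $z>\lambda_{\max}(A)\ge1$.

Put $\chi_j=-\omega_j=\|h_j\|^2/|r_j|+w_j$. From $0\prec zI-A\preceq zI-x_jh_jh_j^\top$ we get
$$w_j<\chi_j\le z,\qquad|\theta_j|=\frac{w_j}{\chi_j-w_j}.$$

The function $\psi(w)=w/(\sqrt z-\sqrt w)^2$ is convex on $[0,z)$, since $\psi'(w)=\sqrt z/(\sqrt z-\sqrt w)^3$. Let $\psi_0$ be its tangent line at $1/\beta$, and let $\mu>0$ be the slope. Since $\psi_0(0)\le\psi(0)=0$, we have $\psi_0(w)\le\min(\psi(w),\mu w)$.

Define $\chi_*\in(0,z)$ by $\chi_*/(z-\chi_*)=\mu z$. Let $F(\chi)=\chi/(z-\chi)$ on $[0,\chi_*]$. Extend $F$ by its tangent line on $[\chi_*,z]$, and continuously by constants on either side of $[0,z]$. Then $F$ is nondecreasing, and is convex on $(-\infty,z]$. So $\Phi(t)=-F(-t)$ is a test function for large $K$.

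We have $1/|m_v|\in(0,z]$, and $(z/\chi-1)F(\chi)\le1$ on $(0,z]$. Hence (8) gives
$$\sum_j|\theta_j|F(\chi_j)\le(1+\varepsilon_1)d .$$

If $\chi_j\le\chi_*$, the inequality $(\chi-w)(z-\chi)\le\chi(\sqrt z-\sqrt w)^2$ gives $|\theta_j|F(\chi_j)\ge\psi(w_j)$. If $\chi_j>\chi_*$, then $|\theta_j|F(\chi_j)\ge(w_j/z)F(\chi_*)=\mu w_j$. In both cases the term is at least $\psi_0(w_j)$. Summing,
$$1+\varepsilon_1\ge\beta\,\psi(1/\beta)=\big(\sqrt z-\beta^{-1/2}\big)^{-2}.$$
The right side is a constant greater than $1$. This is a contradiction for small $\varepsilon_1$, and Theorem 1 is proved. ∎

## 6. Proofs of the corollaries

Let $H=(h_1\cdots h_n)$. We apply Theorem 1 with a sufficiently small error $\varepsilon'$. We may assume $d$ is large, since Label Cover instances of bounded size can be solved directly.

**Corollary 2.** Take $\beta=1$, $s=d$ and
$$C=\frac{H^\top H+\eta_0I}{1+\eta_0}.$$
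This is a sparse correlation matrix with condition number at most $1+D/\eta_0$. In the YES case some $C[S,S]$ equals $I$. In the NO case, with $A=\sum_{j\in S}h_jh_j^\top$,
$$\det C[S,S]\le\det(A+\eta_0I)\le(1/\mathrm e+\varepsilon')^s .$$

For simplices, use the convex hull of $0,h_1,\dots,h_n$. Some largest simplex has its vertices among these points. Its volume is at least $1/d!$ in the YES case. In the NO case, expanding the volume determinant along its row of ones bounds the volume by $(d+1)(1/\mathrm e+\varepsilon')^{d/2}/d!$.

For partition constraints, group the vectors by the vertex $u$ and their column number in $J_\alpha O_\alpha$. There are $d$ groups, and the YES solution takes one vector from each.

**Corollary 3.** Write $C=FF^\top$. By [PFL, Section 3], the generalized factorization bound is the maximum of $\Gamma_t(F^\top\operatorname{diag}(x)F)$ over $x\in[0,1]^n$ with $\sum x_j=s$. Here $\Gamma_t$ is Nikolov's concave spectral function. We need two of its properties [N]. First, $\Gamma_t(cB)=\Gamma_t(B)+t\log c$ for $c>0$. Second, Nikolov's rounding analysis shows that every $x'\ge0$ with $\sum x'_j=t$ satisfies
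$$\Gamma_t(F^\top\operatorname{diag}(x')F)\le z(C,t,t)+\log(t^t/t!).$$
We also have
$$z(C,t,t)\le z(C,s,t)\le z(C,t,t)+\log\binom st. \tag{15}$$
The first inequality is eigenvalue interlacing. For the second, the product of the $t$ largest eigenvalues of $C[S,S]$ is at most the sum of its $t\times t$ principal minors. Taking $x'=(t/s)x$ and using $t^t/t!\le\mathrm e^t$ proves the gap bound.

If $s-t=o(t)$, then $\log\binom st=o(t)$. The hardness follows from (15) and the instances of Corollary 2, which have $n=|\Sigma_U|\,t\ge2t$.

For $s=\beta t$, take $t=d$ and $C=H^\top H$. The objective is then $\log\det\sum_{j\in S}h_jh_j^\top$. Its maximum is at least $0$ in the YES case. In the NO case it is at most $t\log\big((1+\varepsilon')(\rho_{\rm D}(\beta)+\varepsilon')\big)$, by rescaling to trace $d$.

**Corollary 4.** In the YES case, a design without repetitions has value $1$ under all three criteria. Every design has trace at most $(1+\varepsilon')d$, and each criterion is homogeneous of degree one. So in the NO case each criterion is at most $(1+\varepsilon')(\rho+\varepsilon')$, where $\rho$ is the corresponding constant.

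**Corollary 5.** Consider the polytope $\{c\ge0:\sum_jc_jh_jh_j^\top=I\}$. If it is empty, we are in the NO case. Otherwise, find a point of maximal support by linear programming, and discard the vectors outside that support. In the YES case the exact sparsifier survives. In the NO case, conclusions 3 and 4 show that every reweighting with $\beta d$ terms has condition number greater than $\kappa(\beta)-\varepsilon$. ∎
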